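\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Grothendieck's theorem and $H^\infty$ in several variables]{On Grothendieck's theorem in several complex variables\\ and the isomorphic type of $H^\infty$}
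\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite-dimensional Banach space is almost isometric to an almost contractively complemented subspace of the ball algebra, and of the polydisc algebra, in any dimension $d\geq2$. In particular, the dual of the ball algebra has no finite cotype and fails Grothendieck's theorem. We then identify the Banach space of bounded holomorphic functions. If $\Omega\subset\C^d$, $d\geq 2$, is a bounded symmetric domain or a bounded convex domain with $C^2$ boundary, then $H^\infty(\Omega)$ is isomorphic to Johnson's complementably universal space $C_\infty$. Thus $H^\infty(\B_d)$ and $H^\infty(\D^{d'})$ are isomorphic for all $d,d'\geq2$. For every bounded domain with $C^2$ boundary in dimension at least two, as well as for polydiscs, $H^\infty(\Omega)$ fails the approximation property and the Dunford--Pettis property, and is not a Grothendieck space.
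\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's theorem \cite{Gro}, in the form given to it by Lindenstrauss and Pe\l czy\'nski \cite{LP}, states that each bounded operator from $L_1$ to $\ell_2$ is $1$-summing. A Banach space sharing this property with $L_1$ is called a G.T. space. Starting from the tensor product version of the theorem, Gupta, Misra and Ray \cite{GMR} attach the constant
\[
K_G(E,Z)=\sup\big\{\|A\otimes\id_Z\|_{E\check\otimes Z\to E^*\hat\otimes Z}:\|A\|_{E\to E^*}\leq1\big\}
\]
to a finite-dimensional space $E$ and a Banach space $Z$. They call $((E_n)_{n\geq1},Z)$ a \emph{Grothendieck pair} if the corresponding bound holds uniformly for all maps $E_m\to E_n^*$, and ask which pairs have this property. They show that $Z$ and $Z^*$ must have finite cotype. Together with the recent proof of the cotype--cotype conjecture \cite{OAI}, this reduces the question to $Z=\ell_2$ when $Z$ is infinite-dimensional and has the approximation property.

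What remains is to decide which natural spaces $E_n$ can occur. Besides $\ell_\infty^n$, the example in \cite[Example 4.3]{GMR} is the space of polynomials of degree at most $n$ in one complex variable, with the supremum norm on the disc $\D$. It rests on Bourgain's theorem \cite{Bo1} that $L_1/H_0^1$ and the dual of the disc algebra are G.T. spaces of cotype $2$. In this article we determine what happens in several variables.

All spaces are complex. We write $\B_d$ for the Euclidean ball of $\C^d$, $H^\infty(\Omega)$ for the bounded holomorphic functions on a domain $\Omega$, and $A(\Omega)$ for those which extend continuously to $\overline\Omega$. The following problems go back to the early work on these spaces; see \cite{Pel,Pis,GK} for background.
\begin{itemize}
\item Does Bourgain's theorem extend to $A(\B_d)$ or $A(\D^d)$? Do the duals of these algebras at least have finite cotype?
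\item Bourgain also proved that $H^\infty(\D)$ has the Dunford--Pettis property \cite{Bo1} and is a Grothendieck space \cite{Bo2}, and that the ball and polydisc algebras have the Dunford--Pettis property \cite{Bo3}. What can be said about $H^\infty(\Omega)$ in higher dimensions? Does it have the approximation property?
\item Henkin \cite{He} distinguished the polydisc algebras in two or more variables from the ball algebras. Mitiagin and Pe\l czy\'nski \cite{MP} distinguished one variable from several, and Bourgain \cite{Bo4} distinguished the polydisc algebras from one another. Does the Banach space $H^\infty(\Omega)$ remember the shape or the dimension of $\Omega$?
\end{itemize}

Our answers come from a single statement about the factorization constant
\[
\ff(E,Y)=\inf\{\|u\|\|v\|:\ u:E\to Y,\ v:Y\to E,\ vu=\id_E\}.
\]

\begin{theorem}\label{main}
Let $d\geq2$ and let $\Omega$ be $\B_d$ or $\D^d$. Then $\ff(E,A(\Omega))=1$ for every non-zero finite-dimensional Banach space $E$.
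\end{theorem}

Milne \cite{Mi} observed that every Banach space is contractively complemented in \emph{some} uniform algebra. His algebra is generated by the space in question, so the number of variables grows with the dimension. Theorem \ref{main} says that, for finite-dimensional spaces, two variables suffice. Taking $E=\ell_1^n$ and $E=\ell_2^n$, we see that $A(\Omega)^*$ has no finite cotype and is not a G.T. space. It also follows that the polynomials in two or more variables do not form a Grothendieck pair with any infinite-dimensional space (Corollary \ref{gt}).

The theorem is strong enough to identify $H^\infty(\Omega)$.

\begin{definition}[Johnson \cite{Jo}]
Let $(G_n)$ be a sequence of finite-dimensional Banach spaces which is dense in the Banach--Mazur compactum of each dimension, with each term repeated infinitely often. Set $C_\infty=(\sum_n G_n)_{\ell_\infty}$.
\end{definition}

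\begin{theorem}\label{iso}
Let $\Omega\subset\C^d$, $d\geq2$, be a bounded symmetric domain or a bounded domain with $C^2$ boundary. Then $C_\infty$ is isomorphic to a complemented subspace of $H^\infty(\Omega)$. If $\Omega$ is symmetric, or is convex with $C^2$ boundary, then $H^\infty(\Omega)$ is isomorphic to $C_\infty$. In particular,
\[
H^\infty(\B_d)\cong H^\infty(\D^{d'})\qquad\text{for all }d,d'\geq2 .
\]
\end{theorem}

\begin{corollary}\label{ap}
For every domain $\Omega$ in Theorem \ref{iso}, the dual of each separable Banach space is isomorphic to a complemented subspace of $H^\infty(\Omega)$. Hence $H^\infty(\Omega)$ fails the approximation property and the Dunford--Pettis property, and it is not a Grothendieck space.
\end{corollary}

Our arguments say nothing about the approximation property of $H^\infty(\D)$. They use the fact that, in two variables, a non-zero holomorphic function can vanish on the boundary of an analytic disc.

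The proof of Theorem \ref{main} has two parts. The first shows that the ideal of functions vanishing on a suitable curve $V$ is locally complemented, with a constant that does not depend on $V$. We plant small copies of $V$, by means of automorphisms, along the boundary of $V$, and repeat this inside each copy. A function vanishing on $V$ can be placed on all copies at once, because the new copies lie where the old functions are small. On the other hand, the values of a bounded function at the centres of successive copies nearly form a martingale. The function is therefore almost constant on most copies of $V$, and a signed average over the copies almost vanishes on $V$. The way the centres sample a disc is related to the dominating sequences of Brown, Shields and Zeller \cite{BSZ}.

In the second part we divide by the equation of $V$. This turns the ideal into a space with a weighted supremum norm, and in the limit every positive continuous weight on $\T^2$ is obtained. A suitable weight imposes any prescribed system of linear relations on the coordinates of $\ell_\infty^m$.

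Section \ref{prel} contains notation, and Section \ref{prep} contains the lemmas on automorphisms. Ideals are treated in Section \ref{ideals} and weights in Section \ref{weights}, where Theorem \ref{main} is proved. The applications, including Theorem \ref{iso}, are in Section \ref{appl}.

\section{Preliminaries}\label{prel}

We refer to \cite{DJT} for summing operators and cotype. Throughout, $E$ is a non-zero finite-dimensional Banach space. Until Section \ref{appl}, $\Omega$ is $\D^2$ or $\B_2$, and the norm of a function is the supremum norm on $\Omega$ unless another one is indicated. We will often use the following observation: if $u_n:E\to Y$, $v_n:Y\to E$ and $v_nu_n\to\id_E$, then $\ff(E,Y)\leq\limsup\|u_n\|\|v_n\|$. To see this, replace $v_n$ by $(v_nu_n)^{-1}v_n$.

\subsection{Spaces of power series}
A linear map on the space $\C[[z_1,z_2]]$ of formal power series has \emph{finite order} if it depends on only finitely many coefficients.

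\begin{definition}
Let $Y$ be a normed space of formal power series containing the polynomials. We write $\ff_0(E,Y)$ for the infimum of $\|u\|\|v\|$ over all factorizations $vu=\id_E$ through $Y$ in which $u(E)$ consists of polynomials and $v$ has finite order.
\end{definition}

For a non-zero polynomial $h$, let
\[
H_h(\Omega)=\{G\in\C[[z_1,z_2]]:hG\in H^\infty(\Omega)\},\qquad \|G\|=\|hG\| .
\]
A \emph{weight} is a strictly positive continuous function $\omega$ on $\T^2$. For $F\in H^\infty(\D^2)$, put $\|F\|_\omega=\operatorname{ess\,sup}_{\T^2}\omega|F|$. We write $H_{h,\omega}$ for $H_h(\D^2)$ with the norm $\|hG\|_\omega$.

If $h$ vanishes to order $s$ at the origin, then the terms of $hG$ of degree less than $n+s$ determine the terms of $G$ of degree less than $n$. Consequently,
\begin{equation}\label{coef}
\text{each coefficient of $G$ is a fixed finite linear combination of coefficients of $hG$.}
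\end{equation}

\subsection{Fej\'er means}
Fix integers $a,b\geq1$ and let $\tau_\zeta z=(\zeta^bz_1,\zeta^az_2)$ for $\zeta\in\T$. For $G=\sum G_\alpha z^\alpha$, define the polynomial
\[
K_nG=\sum_\alpha\Big(1-\frac{b\alpha_1+a\alpha_2}{n}\Big)_+G_\alpha z^\alpha .
\]
Suppose that $h\circ\tau_\zeta=\zeta^sh$ and that $hG$ is bounded. With $k_n$ the Fej\'er kernel and $d\zeta$ normalized Lebesgue measure, comparison of coefficients gives
\[
hK_nG=\int_\T k_n(\zeta)\,\bar\zeta^{\,s}\,(hG)\circ\tau_\zeta\,d\zeta .
\]
It follows that
\begin{equation}\label{fejer}
\|hK_nG\|\leq\|hG\|,\qquad \|hK_nG\|_\omega\leq(1+\eps_n)\|hG\|_\omega ,
\end{equation}
where $\eps_n\to0$ depends only on $\omega,a,b$, since $\omega$ is positive and uniformly continuous. Conversely, if $G$ is a formal series with $\limsup_n\|K_nG\|_\omega\leq1$, then weak$^*$ compactness shows that $G\in H^\infty(\D^2)$ and $\|G\|_\omega\leq1$.

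Replacing $u$ and $v$ by $K_nu$ and $vK_n$, we obtain
\begin{equation}\label{reg}
\ff_0(E,H^\infty(\Omega))=\ff(E,A(\Omega)),\qquad \ff_0(E,H_{1,\omega})=\ff\big(E,(A(\D^2),\|\cdot\|_\omega)\big).
\end{equation}

\subsection{Admissible discs}
An \emph{admissible disc} is a map of the form
\[
\begin{aligned}
\lambda(t)&=(t^b,ct^a),&& a,b\geq1\text{ coprime},\ |c|=1,&&\text{if }\Omega=\D^2,\\
\lambda(t)&=t\xi,&& \xi\in\partial\B_2,&&\text{if }\Omega=\B_2 .
\end{aligned}
\]
It is injective on $\T$ and maps $\T$ into $\partial\Omega$. Its image $\lambda(\D)$ is the zero set in $\Omega$ of an irreducible polynomial, namely $c^bz_1^a-z_2^b$ or a linear form. We call $h$ an \emph{admissible polynomial} if it is a product of pairwise non-proportional factors of this kind, at least one of which is linear. Such an $h$ is reduced. Hence every holomorphic function vanishing on its zero set in $\Omega$ is divisible by $h$.

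We single out one disc $D$, a retraction $R$ onto it, and two polynomials:
\[
\begin{array}{c|cccc}
\Omega& D& R(z)&\delta_0&\delta_1\\ \hline
\D^2&\{z_1=z_2\}&(z_1,z_1)&z_1-z_2&(1+z_1)^4(1+z_2)^4\\
\B_2&\{z_2=0\}&(z_1,0)&z_2&(1+z_1)^4
\end{array}
\]
Put $\delta=\delta_0\delta_1$.

For $-1<\rho<1$, let $\mu_\rho(t)=(t-\rho)/(1-\rho t)$ and $\chi_\rho=(1+\mu_\rho)/2$. Then $|\chi_\rho|\leq1$ on $\overline\D$, $\chi_\rho(-1)=0$, and $\chi_\rho\to1$ locally uniformly in $\D$ as $\rho\to-1$. By a \emph{cut-off} we mean $\chi_\rho(z_1)^4\chi_\rho(z_2)^4$ on $\D^2$, and $\chi_\rho(z_1)^4$ on $\B_2$. Suppose that $g$ is holomorphic near $\overline\Omega$ and vanishes on $D$. Then $|g|=|g-g\circ R|\leq C|\delta_0|$ on $\overline\Omega$. Thus, for every cut-off $\chi$, there is a constant $M$ such that
\begin{equation}\label{cut}
|\chi g|\leq M|\delta|\quad\text{on }\overline\Omega .
\end{equation}

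\section{Preparatory lemmas}\label{prep}

Fix an admissible disc $\lambda$. For $0<r<1$ and $\zeta\in\T$, we define an automorphism $\sigma_{r,\zeta}$ of $\Omega$ taking $\lambda(r\zeta)$ to $0$, and a function $\varrho$ on $\overline\Omega\times\T$. On the bidisc, let
\[
\sigma_{r,\zeta}(z)=\big(\mu_{r^b}(\bar\zeta^bz_1),\ \mu_{r^a}(\bar c\bar\zeta^az_2)\big),\qquad \varrho(z,\zeta)=|z_1-\zeta^b|+|z_2-c\zeta^a| .
\]
On the ball, choose unitary coordinates $(w_1,w_2)$ in which $\xi=(1,0)$, and let
\[
\sigma_{r,\zeta}(z)=\Big(\mu_r(\bar\zeta w_1),\ \frac{\sqrt{1-r^2}\,w_2}{1-r\bar\zeta w_1}\Big),\qquad \varrho(z,\zeta)=|w_1-\zeta| .
\]
In both cases $\varrho$ is continuous and vanishes exactly when $z=\lambda(\zeta)$. Moreover, for some $c_0>0$,
\begin{equation}\label{tri}
\varrho(z,\zeta)+\varrho(z,\zeta')\geq c_0|\zeta-\zeta'| .
\end{equation}
For the bidisc this follows on writing $\zeta=(\zeta^b)^x(\zeta^a)^y$ with integers $x,y$ such that $bx+ay=1$.

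\begin{lemma}\label{env}
The following hold, with $C$ depending only on $\lambda$.
\begin{itemize}
\item[(i)] $|\delta(\sigma_{r,\zeta}z)|\leq C\big(1+\varrho(z,\zeta)/(1-r)\big)^{-4}$ for $z\in\overline\Omega$.
\item[(ii)] As $r\to1$, $\delta\circ\sigma_{r,\zeta}\to0$ uniformly on $\lambda(\T)$ and uniformly in $\zeta$.
\item[(iii)] Let $S,n\geq1$ be integers and $r=e^{-1/(Sn)}$. For each $z\in\overline\Omega$ there is an $n$-th root of unity $\zeta_*$ such that
\[
\sum_{\zeta^n=1,\ \zeta\neq\zeta_*}|\delta(\sigma_{r,\zeta}z)|\leq CS^{-4}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $0<\rho<1$ and $|w|\leq1$, we have $3|1-\rho w|\geq(1-\rho)+|1-w|$. Hence
\[
|1+\mu_\rho(w)|=\frac{(1-\rho)|1+w|}{|1-\rho w|}\leq6\Big(1+\frac{|1-w|}{1-\rho}\Big)^{-1}.
\]
Apply this to the factors of $\delta_1$. Since $1-r^b\leq b(1-r)$, $1-r^a\leq a(1-r)$ and $|\delta_0|\leq2$, we get (i).

On the ball, $\delta_0\circ\sigma_{r,\zeta}$ vanishes on $\lambda(\T)$, so (ii) is clear. On the bidisc, write $z=\lambda(\zeta e^{i\theta})$ with $|\theta|\leq\pi$ and $\theta=(1-r)x$. By (i) and \eqref{tri}, $|\delta(\sigma_{r,\zeta}z)|\leq C'(1+|x|)^{-4}$. The two coordinates of $\sigma_{r,\zeta}z$ are $\mu_{r^b}(e^{ib\theta})$ and $\mu_{r^a}(e^{ia\theta})$. Both tend to $(1+ix)/(1-ix)$ as $r\to1$, uniformly for bounded $x$. Thus their difference $\delta_0(\sigma_{r,\zeta}z)$ tends to zero for such $x$, which proves (ii).

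For (iii), let $\zeta_*$ minimize $\varrho(z,\cdot)$ among the $n$-th roots of unity. If $\zeta$ lies $\nu$ steps from $\zeta_*$, counted along the shorter arc, then \eqref{tri} gives $\varrho(z,\zeta)\geq c_0|\zeta-\zeta_*|/2\geq 2c_0\nu/n$. As $1-r\leq1/(Sn)$, the corresponding term is at most $C(2c_0S\nu)^{-4}$. Summing over $\nu\geq1$ completes the proof.
\end{proof}

The points in (iii) are too sparse to determine a bounded function on the disc. The next lemma shows that $S^3$ such sets suffice for our purpose.

\begin{lemma}\label{sample}
Let $S\geq2$, $T=S^3$, $n_1<\dots<n_T$ and $r_k=e^{-1/(Sn_k)}$. Choose $k\in\{1,\dots,T\}$ uniformly at random, then choose an $n_k$-th root of unity $\zeta$ uniformly, and put $t=r_k\zeta$. If $f(t)=\sum_{q\geq0}f_qt^q$ is bounded by $1$ on $\D$, then
\[
|\Ex f(t)-f_0|\leq S^{-1/2},\qquad \Ex|f(t)|^2\geq\sum_{q\geq0}4^{-q}|f_q|^2-3S^{-1/2}-4^{-n_1}.
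\]
\end{lemma}

\begin{proof}
For $0\leq q<n_1$,
\[
\frac1{n_k}\sum_{\zeta^{n_k}=1}\bar\zeta^qf(r_k\zeta)=r_k^q(f_q+e_{k,q}),\qquad e_{k,q}=\sum_{j\geq1}e^{-j/S}f_{q+jn_k}.
\]
For fixed $j\geq1$ the integers $q+jn_k$ are distinct, and $\sum|f_q|^2\leq1$. The Cauchy--Schwarz inequality gives
\[
\frac1T\sum_k|e_{k,q}|\leq T^{-1/2}\sum_{j\geq1}e^{-j/S}\leq S^{-1/2}.
\]
The case $q=0$ is the first assertion. Since $r_k\geq1/2$, Bessel's inequality yields
\[
\frac1{n_k}\sum_{\zeta^{n_k}=1}|f(r_k\zeta)|^2\geq\sum_{q<n_1}4^{-q}\big(|f_q|^2-2|e_{k,q}|\big).
\]
Averaging over $k$ gives the second.
\end{proof}

Now let $\lambda_1,\dots,\lambda_L$ be admissible discs with distinct images. Set $V=\bigcup_l\lambda_l(\D)$ and $K=\bigcup_l\lambda_l(\T)$. For $F$ holomorphic in $\Omega$, define the seminorm
\[
\osc(F)=\Big(\frac1L\sum_{l=1}^L\int_\T|F(\lambda_l(\zeta/2))-F(0)|^2\,d\zeta\Big)^{1/2}.
\]
It is continuous for locally uniform convergence, and it vanishes exactly when $F$ is constant on $V$. Also, $|F(0)|^2+\osc(F)^2\leq\|F\|^2$.

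\begin{lemma}\label{pack}
Let $\eta>0$ and let $U$ be an open neighbourhood of $K$ in $\overline\Omega$. There is a finite family $(\sigma_j)$ of automorphisms of $\Omega$, and a probability vector $(p_j)$, with the following properties.
\begin{itemize}
\item[(a)] For each $z\in\overline\Omega$ there is an index $j_*$ with $\sum_{j\neq j_*}|\delta(\sigma_jz)|\leq\eta$.
\item[(b)] $\sum_j|\delta(\sigma_jz)|\leq\eta$ for $z\in K\cup(\overline\Omega\setminus U)$.
\item[(c)] Let $\psi=\sigma_j^{-1}$ with probability $p_j$. Whenever $\|F\|\leq1$,
\[
|\Ex F(\psi(0))-F(0)|\leq\eta,\qquad \Ex|F(\psi(0))|^2\geq|F(0)|^2+\osc(F)^2-\eta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\eta<1$. Distinct curves $\lambda_l(\T)$ meet in finite sets. For each $l$, choose a finite union $O_l\subset\T$ of open arcs, of normalized length less than $\eta/10$, such that $\lambda_l(\T\setminus O_l)$ misses the other curves.

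Fix a large integer $S$. The \emph{generation} $(l,n)$ consists of the automorphisms $\sigma_{r,\zeta}$ associated with $\lambda_l$ for which $r=e^{-1/(Sn)}$, $\zeta^n=1$ and $\zeta\notin O_l$. Let $B_{l,n}$ be the maximum of $|\delta\circ\sigma|$ over this generation. As $n\to\infty$, $B_{l,n}\to0$ uniformly on $\lambda_l(\T)$ by Lemma \ref{env}(ii). By Lemma \ref{env}(i), the same holds on the other curves $\lambda_{l'}(\T)$ and on each compact subset of $\overline\Omega\setminus K$.

We can therefore choose $S^3$ generations for each $l$, one after another and with $n$ increasing, so that the compact sets $\{B_{l,n}\geq S^{-4}\}$ are pairwise disjoint and contained in $U\setminus K$. Indeed, the sets already chosen and $\overline\Omega\setminus U$ together form a compact subset of $\overline\Omega\setminus K$. Let $(\sigma_j)$ list the members of all the chosen generations.

At any point $z$, at most one generation has $B_{l,n}(z)\geq S^{-4}$. On $K\cup(\overline\Omega\setminus U)$, none does. By Lemma \ref{env}(iii), the sums in (a) and (b) are at most $LS^3(C+1)S^{-4}$. This is less than $\eta$ for large $S$.

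To define $(p_j)$, choose $l$ uniformly, then choose $t=r\zeta$ as in Lemma \ref{sample}, and condition on the event $\zeta\notin O_l$. Note that $\sigma_{r,\zeta}^{-1}(0)=\lambda_l(t)$. If all the integers $n$ are large, the discarded event has probability less than $\eta/10$. Conditioning then changes the mean of a function bounded by $1$ by at most $\eta/5$. Hence (c) follows from Lemma \ref{sample}, applied to the functions $F\circ\lambda_l$, once $S$ and the integers $n$ are large enough.
\end{proof}

\section{Local complementation of ideals}\label{ideals}

We keep the notation $V$, $K$, $\osc$, and assume that $D$ is one of the discs making up $V$. All random automorphisms below take finitely many values.

\begin{proposition}\label{tree}
Let $X$ be a finite-dimensional space of polynomials vanishing on $V$. Let $k\geq0$ and $\eps>0$, and let $Q\subset\Omega$ be compact. There is a linear map $J$ on $X$, whose values are holomorphic near $\overline\Omega$ and vanish on $D$, and there are random automorphisms $\phi_0,\dots,\phi_k$, such that for $g$ in the unit ball of $X$ and $F$ in the unit ball of $H^\infty(\Omega)$:
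\begin{itemize}
\item[(i)] $\|Jg\|\leq1+\eps$;
\item[(ii)] $|(Jg)\circ\phi-(-1)^ig|\leq\eps$ on $Q$, for each $i$ and each value $\phi$ of $\phi_i$;
\item[(iii)] $|\Ex F(\phi_i(0))-F(0)|\leq\eps$ for each $i$;
\item[(iv)] $|F(0)|^2+\sum_{i=0}^k\Ex\osc(F\circ\phi_i)^2\leq1+\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $k$, and may assume that $\eps<1$. For $k=0$, let $J$ be the inclusion and let $\phi_0$ be the identity.

Suppose that $J,\phi_0,\dots,\phi_k$ have been found for $\eps/4$ and $Q$. Let $Q'$ be the union of the sets $\phi(Q)$ over all values $\phi$ of the $\phi_i$. Multiply $J$ by a cut-off which is close to $1$ on $Q'$. Then (i) is preserved and (ii) holds with $\eps/2$. By \eqref{cut} and finite dimensionality, we now also have
\[
|Jg|\leq M|\delta|\quad\text{on }\overline\Omega,\qquad g\in X,\ \|g\|\leq1,
\]
for some constant $M$.

Let $\eta>0$ be small. The members of $X$ vanish on $K$. So $K$ has an open neighbourhood $U$, disjoint from $Q$, on which $|g|\leq\eta$ for all $g$ in the unit ball of $X$. Apply Lemma \ref{pack}, and define
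\[
J'g=g-\sum_j(Jg)\circ\sigma_j .
\]
Let $\|g\|\leq1$. Properties (a) and (b) give
\begin{equation}\label{Jbounds}
|J'g-g|\leq M\eta\ \text{ on }K\cup(\overline\Omega\setminus U),\qquad |J'g|\leq\eta+\|Jg\|+M\eta\ \text{ on }U .
\end{equation}
In particular, $\|J'g\|\leq1+\eps/4+(M+1)\eta$.

Next, suppose that $|\delta(w)|>\eta$, and put $z=\sigma_j^{-1}w$. Then $z\in U$ by (b), and the exceptional index in (a) must be $j$. Thus
\[
|(J'g)(\sigma_j^{-1}w)+(Jg)(w)|\leq(M+1)\eta\qquad\text{whenever }|\delta(w)|>\eta .
\]
The holomorphic functions $(J'g)\circ\sigma_j^{-1}+Jg$ are uniformly bounded. Any locally uniform limit of them as $\eta\to0$ vanishes where $\delta\neq0$, and hence vanishes identically. By Montel's theorem, for $\eta$ small enough,
\begin{equation}\label{copy}
|(J'g)\circ\sigma_j^{-1}+Jg|\leq\eps/4\quad\text{on }Q',\ \text{for all $j$ and all $\|g\|\leq1$}.
\end{equation}

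To restore vanishing on $D$, set $J''g=J'g-(J'g)\circ R$. The boundary circle of $D$ lies in $K$. Hence \eqref{Jbounds} and the maximum principle on $D$ give $\|J''g-J'g\|\leq M\eta$.

Take $\psi$ from Lemma \ref{pack}, independent of the $\phi_i$. Put $\phi'_0=\id$ and $\phi'_{i+1}=\psi\circ\phi_i$. We check the four conditions for $J''$ and $\phi'_0,\dots,\phi'_{k+1}$, with $\eta$ small.

Condition (i) has been verified. Condition (ii) follows from \eqref{Jbounds} for $i=0$, and from \eqref{copy} and the induction hypothesis for $i\geq1$. For (iii), apply the induction hypothesis to $F\circ\psi$, average over $\psi$, and use (c). Doing the same with (iv) gives
\[
\Ex|F(\psi(0))|^2+\sum_{i=1}^{k+1}\Ex\osc(F\circ\phi'_i)^2\leq1+\eps/4 .
\]
By (c), the first term is at least $|F(0)|^2+\osc(F\circ\phi'_0)^2-\eta$. This completes the induction.
\end{proof}

\begin{theorem}\label{ideal}
If $h$ is an admissible polynomial for $\Omega$, then
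\[
\ff(E,A(\Omega))\leq\ff_0(E,H_h(\Omega)).
\]
\end{theorem}

\begin{proof}
After a linear automorphism of $\Omega$, we may assume that $\delta_0$ is a factor of $h$. Let $V$ be the zero set of $h$ in $\Omega$. Take a factorization $vu=\id_E$ through $H_h(\Omega)$ as in the definition of $\ff_0$. By \eqref{coef}, there is a map $\tilde v$ of finite order such that $\tilde v(hG)=v(G)$ for every formal series $G$.

Apply Proposition \ref{tree} to $X=h\,u(E)$, with $\eps=1/k$ and $Q=(1-1/k)\overline\Omega$. Call the resulting map $J_k$, and define a contraction on $H^\infty(\Omega)$ by
\[
P_kF=\frac1{k+1}\sum_{i=0}^k(-1)^i\,\Ex[F\circ\phi_i].
\]
By (ii), $P_kJ_kg\to g$ locally uniformly for $g\in X$. For $\|F\|\leq1$, conditions (iii) and (iv) give
\begin{equation}\label{small}
|P_kF(0)|\leq\frac2k,\qquad \osc(P_kF)\leq\frac1{k+1}\sum_{i=0}^k\Ex\osc(F\circ\phi_i)\leq\Big(\frac2{k+1}\Big)^{1/2}.
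\end{equation}

Put $u_kx=J_k(h\,u(x))$ and $v_k=\tilde vP_k$. Then $v_ku_k\to\id_E$ and $\limsup\|u_k\|\leq\|u\|$. It remains to show that $\limsup\|v_k\|\leq\|v\|$.

Let $\|F_k\|\leq1$. Every subsequence of $(P_kF_k)$ has a further subsequence converging locally uniformly to some $F$ with $\|F\|\leq1$. By \eqref{small}, $F$ vanishes on $V$. So $F=hG$ with $G$ in the unit ball of $H_h(\Omega)$. Along this subsequence, $v_kF_k\to\tilde v(F)=v(G)$, which has norm at most $\|v\|$. The theorem follows.
\end{proof}

\section{Weighted norms on the torus}\label{weights}

We first show that weighted bidisc algebras contain all finite-dimensional spaces. The construction uses two families of analytic discs. A disc of the first family carries one coordinate of $\ell_\infty^m$. A disc of the second family crosses all those of the first near the origin, and imposes one linear relation.

\begin{proposition}\label{gadget}
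For every $E$ and every $\kappa>1$, there is a weight $\omega$ with $\ff_0(E,H_{1,\omega})<\kappa$.
\end{proposition}

\begin{proof}
We may assume that $E$ is a subspace of $\ell_\infty^m$, since such subspaces approximate every $E$ in the Banach--Mazur distance. Repeating each coordinate twice, we may also assume that $E$ contains no coordinate vector. Then the annihilator of $E$ lies in no coordinate hyperplane, so it has a basis of vectors with no zero entries. Thus
\[
E=\Big\{x\in\C^m:\ \sum_{i=1}^ma_{ji}x_i=0,\ 1\leq j\leq k\Big\},\qquad a_{ji}\neq0 .
\]
Fix a projection $\Pi$ of $\ell_\infty^m$ onto $E$. Below, $\eps>0$ is small and $C$ denotes constants independent of $\eps$. We have
\begin{equation}\label{proj}
\|x-\Pi x\|\leq C\max_j\Big|\sum_ia_{ji}x_i\Big| .
\end{equation}

\smallskip\noindent\emph{The discs.} Consider the automorphisms of $\D$
\[
\varphi_i=\mu_{\tanh(2\eps i)}\quad(1\leq i\leq m),\qquad \psi_j=-\mu_{\tanh(2\eps mj)}\quad(1\leq j\leq k).
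\]
Two distinct M\"obius maps agree at two points of the Riemann sphere, counted with multiplicity. Two maps of the same family agree at $\pm1$. Since $\mu_{\tanh s}(\tanh x)=\tanh(x-s)$, the maps $\varphi_i$ and $\psi_j$ agree at
\[
t_{ij}=\tanh(\eps(i+mj))
\]
and at its reflection $1/t_{ij}$. The points $t_{ij}$ are distinct and of size at most $C\eps$, and their mutual distances are at least $\eps/C$.

Set $\beta_{ij}=\eps^{m-1}\prod_{i'\neq i}(t_{ij}-t_{i'j})^{-1}$ and $\Delta_jf=\sum_i\beta_{ij}f(t_{ij})$. This is $\eps^{m-1}$ times the divided difference of $f$ at $t_{1j},\dots,t_{mj}$. Cauchy's formula gives
\begin{equation}\label{dd}
|\Delta_jf|\leq C\eps^{m-1}\sup_\T|f|,\qquad f\in A(\D).
\end{equation}
Choose zero-free entire functions $g_i$ with $g_i(t_{ij})=a_{ji}/\beta_{ij}$ for all $j$; exponentials of interpolating polynomials will do. These prescribed values are bounded by $C$.

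\smallskip\noindent\emph{The embedding.} For $x\in E$, let $p_{j,x}$ be the polynomial of degree at most $m-1$ with $p_{j,x}(t_{ij})=x_ig_i(t_{ij})$ for $1\leq i\leq m$. Then $\Delta_jp_{j,x}=\sum_ia_{ji}x_i=0$, so its degree is in fact at most $m-2$. Lagrange's formula at the first $m-1$ nodes gives
\begin{equation}\label{lag}
\sup_\T|p_{j,x}|\leq C\eps^{2-m}\|x\| .
\end{equation}

Let $(\theta_\nu,f_\nu)$ run through the $m+k$ pairs $(\varphi_i,x_ig_i)$ and $(\psi_j,p_{j,x})$. Put $\chi(t)=\chi_\rho(-t^2)^{m+k}$, with $\rho$ so close to $-1$ that $\chi(0)\geq1-\eps$. Define
\[
(ux)(z)=\chi(z_1)\sum_\nu f_\nu(z_1)\prod_{\nu'\neq\nu}\frac{z_2-\theta_{\nu'}(z_1)}{\theta_\nu(z_1)-\theta_{\nu'}(z_1)} .
\]
The poles at $z_1=\pm1$ are cancelled by $\chi$. At $z_1=t_{ij}$, only the terms belonging to $\varphi_i$ and $\psi_j$ can have poles. These are simple, and their residues are opposite because $x_ig_i(t_{ij})=p_{j,x}(t_{ij})$. Hence $u$ is a linear map from $E$ to $A(\D^2)$, and
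\[
(ux)(t,\varphi_i(t))=\chi(t)x_ig_i(t),\qquad (ux)(t,\psi_j(t))=\chi(t)p_{j,x}(t).
\]

\smallskip\noindent\emph{The weight.} Let $\eta=\eps\min\{1,\min_i\min_\T|g_i|\}$, and define
\[
\omega(z)^{-1}=\eta+\max\{|(ux)(z)|:x\in E,\ \|x\|\leq1\},\qquad z\in\T^2 .
\]
Then $\|ux\|_\omega\leq\|x\|$. For $G\in A(\D^2)$, put
\[
F_i(t)=\frac{G(t,\varphi_i(t))}{g_i(t)},\qquad v_0G=(F_i(0))_{i=1}^m .
\]
Suppose that $\|G\|_\omega\leq1$. On $\T$, and therefore on $\overline\D$, we have $|F_i|\leq1+\eps$. By \eqref{lag}, we also have $|G(t,\psi_j(t))|\leq C\eps^{2-m}$. Since $\varphi_i(t_{ij})=\psi_j(t_{ij})$, inequality \eqref{dd} yields
\[
\Big|\sum_ia_{ji}F_i(t_{ij})\Big|=\big|\Delta_j\big(G(\cdot,\psi_j(\cdot))\big)\big|\leq C\eps .
\]
The Schwarz lemma gives $|F_i(t_{ij})-F_i(0)|\leq C\eps$. It now follows from \eqref{proj} that $\|\Pi v_0G\|\leq1+C\eps$.

Finally, $v_0ux=\chi(0)x$. So $v=\Pi v_0/\chi(0)$ satisfies $vu=\id_E$ and $\|v\|\leq1+C\eps$. An application of \eqref{reg} completes the proof.
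\end{proof}

The next lemma exchanges a factor of the weight for a product of binomials.

\begin{lemma}\label{binom}
Let $a,b\geq1$ be coprime, let $q$ be a polynomial in one variable with no zeros in $\overline\D$, and put $\kappa(z)=2|q(z_1^a\bar z_2^b)|$ on $\T^2$. For $N>\deg q$ there are polynomials $h_N$, each a constant multiple of a product of $N$ distinct binomials $z_1^a-cz_2^b$ with $|c|=1$, such that
\[
\limsup_{N\to\infty}\ff_0(E,H_{hh_N,\omega})\leq\ff_0(E,H_{h,\omega\kappa})
\]
for every weight $\omega$ and every non-zero polynomial $h$.
\end{lemma}

\begin{proof}
Let
\[
p_N(w)=q(w)+w^N\overline{q(1/\bar w)}=q(w)(1+B_N(w)).
\]
Here $B_N$ is a Blaschke product of degree $N$. Thus $p_N$ has degree $N$, and its zeros are simple and lie on $\T$. The polynomial $h_N(z)=z_2^{bN}p_N(z_1^a/z_2^b)$ has the required form, and $h_N\circ\tau_\zeta=\zeta^{abN}h_N$.

On $\T^2$ we have $|h_N|\leq\kappa$, with equality on the set $\Sigma_N=\{z:B_N(z_1^a\bar z_2^b)=1\}$. The argument of $B_N(e^{i\theta})$ is $N\theta$ plus a fixed continuous function. Hence the sets $\Sigma_N$ converge to $\T^2$ in the Hausdorff metric.

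Take a factorization $vu=\id_E$ through $H_{h,\omega\kappa}$ as in the definition of $\ff_0$. Since $|h_N|\leq\kappa$, the norm of $u$ as a map into $H_{hh_N,\omega}$ is at most $\|u\|$.

To estimate $v$, suppose that $\|hh_NG_N\|_\omega\leq1$. By \eqref{fejer}, applied to $h_N$ and the series $hG_N$,
\[
\max_{\Sigma_N}\ \omega\kappa\,|K_n(hG_N)|\leq1+\eps_n .
\]
For fixed $n$, these polynomials lie in a fixed finite-dimensional space. Therefore
\[
\limsup_{N\to\infty}\|K_n(hG_N)\|_{\omega\kappa}\leq1+\eps_n .
\]
In particular, each coefficient of $hG_N$ stays bounded. By \eqref{coef}, so does each coefficient of $G_N$.

Pass to a subsequence along which $G_N\to G$ coefficientwise. Then $\|K_n(hG)\|_{\omega\kappa}\leq1+\eps_n$ for every $n$, so $G$ lies in the unit ball of $H_{h,\omega\kappa}$. As $v$ has finite order, $v(G_N)\to v(G)$. This shows that the upper limit of the norms of $v$ on $H_{hh_N,\omega}$ is at most $\|v\|$.
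\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to treat $d=2$. Indeed, restriction to the first two coordinates and extension independently of the others are contractions.

\smallskip\noindent\emph{The bidisc.} Let $\eps>0$. Proposition \ref{gadget} gives a weight $\omega$ with $\ff_0(E,H_{1,\omega})<1+\eps$. This inequality survives small uniform perturbations of $\log\omega$.

Approximate $\log\omega$ by a real trigonometric polynomial. Its frequencies $\alpha$ with $\alpha_1\alpha_2\geq0$ contribute the real part of a holomorphic polynomial $g$. Every other frequency is an integer multiple of some $(a,-b)$ with $a,b\geq1$ coprime. By the Fej\'er--Riesz theorem, each positive continuous function on $\T$ is a uniform limit of functions $2|q|$, where $q$ is a polynomial without zeros in $\overline\D$. We may therefore assume that
\[
\omega=|e^g|\,\kappa_1\cdots\kappa_L ,
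\]
where the $\kappa_l$ are as in Lemma \ref{binom} and correspond to distinct pairs $(a_l,b_l)$. We include the pair $(1,1)$, with a constant factor if necessary.

Multiplication by $e^g$ is an isometry of $(A(\D^2),\|\cdot\|_\omega)$ onto $(A(\D^2),\|\cdot\|_{\kappa_1\cdots\kappa_L})$. By \eqref{reg}, we may thus take $g=0$. Now apply Lemma \ref{binom} $L$ times, each time removing one factor $\kappa_l$ and choosing $N$ large enough to keep the strict inequality. We obtain an admissible polynomial $h$ with $\ff_0(E,H_h(\D^2))<1+\eps$. Theorem \ref{ideal} gives $\ff(E,A(\D^2))<1+\eps$.

\smallskip\noindent\emph{The ball.} After a dilation, we may work with $\Omega=\sqrt2\,\B_2$. On $\overline\Omega$ we have $|z_1z_2|\leq1$, with equality exactly on $\T^2$. The polynomial
\[
h_N=(z_1^N-4^{-N}z_2^N)(z_2^N-4^{-N}z_1^N)
\]
is a product of $2N$ pairwise non-proportional linear forms, so it is admissible. It satisfies
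\[
|h_N-(z_1z_2)^N|\leq3\cdot2^{-N}\quad\text{on }\overline\Omega .
\]
Hence $\|h_NG\|_\Omega\to\|G\|_{\T^2}$ for every polynomial $G$, uniformly on bounded subsets of a finite-dimensional space.

Conversely, suppose that $\|h_NG\|_\Omega\leq1$ and $N\geq2$. Then \eqref{fejer}, with $a=b=1$, gives $\|K_nG\|_{\T^2}\leq(1-3\cdot2^{-N})^{-1}$ for all $n$. Thus $G\in H^\infty(\D^2)$, with the same bound. These two estimates show that
\[
\limsup_{N\to\infty}\ff_0(E,H_{h_N}(\Omega))\leq\ff_0(E,H^\infty(\D^2))=1 .
\]
Theorem \ref{ideal} completes the proof.
\end{proof}

\section{Applications}\label{appl}

\subsection{Grothendieck pairs}
Let $\mathcal P_N(\Omega)$ be the space of polynomials of degree at most $N$, with the supremum norm on $\Omega$. By \cite[Proposition 5.1]{GMR}, the positive Grothendieck constant $\gamma(E)$ is the square of the least $C$ such that $\pi_2(v)\leq C\|v\|$ for all $v:E\to\ell_2$.

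\begin{corollary}\label{gt}
Let $d\geq2$ and let $\Omega$ be $\B_d$ or $\D^d$.
\begin{itemize}
\item[(i)] $A(\Omega)^*$ has no finite cotype and is not a G.T. space. Some bounded operator from $A(\Omega)$ to $\ell_2$ is not $2$-summing.
\item[(ii)] As $N\to\infty$, we have $\gamma(\mathcal P_N(\Omega))\to\infty$, and $K_G(\mathcal P_N(\Omega),Z)\to\infty$ for every infinite-dimensional Banach space $Z$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem \ref{main} and \eqref{reg}, each $E$ has a factorization $vu=\id_E$ through $A(\Omega)$ with $\|u\|\leq1$, $\|v\|\leq2$ and $u(E)\subset\mathcal P_N(\Omega)$ for all large $N$.

For $E=\ell_1^n$, the maps $v^*$ embed the spaces $\ell_\infty^n$ uniformly in $A(\Omega)^*$. For $E=\ell_2^n$, the identity $\pi_2(\id_E)=\sqrt n$ gives $\pi_1(u^*)\geq\sqrt n/2$ and $\pi_2(v|_{\mathcal P_N})\geq\sqrt n$. Together with the closed graph theorem, this proves (i) and the assertion about $\gamma$.

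Applying the ideal property of the two tensor norms to this factorization, as in \cite[Lemma 3.5]{GMR}, gives $K_G(\ell_2^n,Z)\leq4K_G(\mathcal P_N(\Omega),Z)$. By Dvoretzky's theorem there is a contraction $w:\ell_2^n\to Z$ with $\|wx\|\geq\|x\|/2$. Its nuclear norm is at least $\pi_2(w)\geq\sqrt n/2$. Taking $A$ to be the identity matrix in the definition of $K_G$, we get $K_G(\ell_2^n,Z)\geq\sqrt n/2$.
\end{proof}

\subsection{The isomorphic type of $H^\infty$}
From now on, $\Omega$ is a domain in $\C^d$.

\begin{definition}
We say that $\Omega$ \emph{almost retracts} onto $\Omega_0\in\{\D^2,\B_2\}$ if, for every $0<\rho<1$, there are holomorphic maps $\alpha:\Omega\to\Omega_0$ and $\beta:\rho\Omega_0\to\Omega$ with $\alpha\circ\beta=\id$.
\end{definition}

The functions $\chi_n$ in the next proof are of the telescoping kind familiar from Jones's interpolation formula \cite{Jones}.

\begin{proposition}\label{sum}
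Suppose that $\Omega$ almost retracts onto $\Omega_0\in\{\D^2,\B_2\}$. For every sequence $(E_n)$ of finite-dimensional spaces, $(\sum E_n)_{\ell_\infty}$ is isomorphic to a complemented subspace of $H^\infty(\Omega)$.
\end{proposition}

\begin{proof}
By Theorem \ref{main} and \eqref{reg}, there are contractions $u_n:E_n\to H^\infty(\Omega_0)$ and maps $v_n$ of finite order with $v_nu_n=\id$ and $\|v_n\|<2$. Since $v_n$ involves only finitely many coefficients, there is $\rho_n<1$ such that
\[
\|v_nF\|\leq2\sup_{Q_n}|F|,\qquad Q_n=\rho_n\overline{\Omega_0},
\]
for all $F$ holomorphic near $Q_n$.

Fix $\eps=1/20$, a point $x_0\in\Omega$, and an exhaustion $(L_n)$ of $\Omega$ by compact sets. We inductively construct holomorphic maps $\alpha_n:\Omega\to\Omega_0$, holomorphic maps $\beta_n$ from a neighbourhood of $Q_n$ into $\Omega$ with $\alpha_n\circ\beta_n=\id$, and holomorphic functions $\phi_n$ on $\Omega$, such that
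\begin{equation}\label{phi}
|\operatorname{Im}\phi_n|\leq\re\phi_n,\qquad |\phi_n|\leq\eps2^{-n}\ \text{ on }L_n\cup\bigcup_{k<n}\beta_k(Q_k),\qquad |e^{-\phi_n}|\leq\eps\ \text{ on }\beta_n(Q_n).
\end{equation}

Let $L$ be the compact set in the middle condition. By Harnack's inequality, the holomorphic functions on $\Omega$ with positive real part and with modulus at most $1$ at $x_0$ have a common bound $M$ on $L$. Given $\Lambda>0$, choose an automorphism $\tau$ of $\Omega_0$ such that $|(1+w_1)/(1-w_1)|\geq\Lambda$ on $\tau(Q_n)$. Take $\alpha,\beta$ from the definition, with $\rho$ so large that $\tau(Q_n)\subset\rho\Omega_0$.

Write $a$ for the first coordinate of $\alpha$. Replacing $\alpha$ by $-\alpha$ and $\beta(w)$ by $\beta(-w)$ if necessary, we may assume that $\re a(x_0)\leq0$. Then
\[
\alpha_n=\tau^{-1}\circ\alpha,\qquad\beta_n=\beta\circ\tau,\qquad\phi_n=\eps2^{-n}M^{-1/2}\Big(\frac{1+a}{1-a}\Big)^{1/2}
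\]
satisfy \eqref{phi} when $\Lambda$ is large.

The series $\Phi_n=\sum_{k\geq n}\phi_k$ converges locally uniformly. Put $\chi_n=e^{-\Phi_{n+1}}-e^{-\Phi_n}$. If $|\operatorname{Im}\phi|\leq\re\phi$, then $|1-e^{-\phi}|\leq\sqrt2(1-e^{-\re\phi})$. Hence
\[
|\chi_n|\leq\sqrt2\big(e^{-\re\Phi_{n+1}}-e^{-\re\Phi_n}\big),\qquad\sum_n|\chi_n|\leq\sqrt2 .
\]
On $\beta_n(Q_n)$ we have $|\Phi_{n+1}|\leq\eps$ and $|e^{-\Phi_n}|\leq\eps$. It follows that, on this set,
\[
|1-\chi_n|+\sum_{k\neq n}|\chi_k|\leq2\eps+2\sqrt2\,\eps\leq5\eps .
\]

For $x=(x_n)\in(\sum E_n)_{\ell_\infty}$ and $F\in H^\infty(\Omega)$, define
\[
Ux=\sum_n\chi_n\cdot(u_nx_n)\circ\alpha_n,\qquad WF=\big(v_n(F\circ\beta_n)\big)_n .
\]
Then $\|U\|\leq\sqrt2$ and $\|W\|\leq2$. On $Q_n$ we have $|(Ux)\circ\beta_n-u_nx_n|\leq5\eps\|x\|$, so $\|WU-\id\|\leq1/2$. Thus $WU$ is invertible, which proves the proposition.
\end{proof}

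In one variable, the identification of $H^\infty$ with an $\ell_\infty$-sum of polynomial spaces is due to Bourgain and Pe\l czy\'nski; see \cite[Example 4.3]{GMR}. The last step below uses the same decomposition method.

\begin{proof}[Proof of Theorem \ref{iso}]
We first check that Proposition \ref{sum} applies.

In its Harish-Chandra realization, a bounded symmetric domain is the unit ball of a norm on $\C^d$. If its rank is one, the norm is Euclidean, and $\B_2$ is a linear retract. Otherwise the normed space contains $\ell_\infty^2$ isometrically, by the polydisc theorem. Then $\D^2$ is a linear retract, by the Hahn--Banach theorem.

Suppose next that $\Omega$ is bounded with $C^2$ boundary. At a boundary point farthest from the origin, $\Omega$ touches the boundary of an enclosing ball. We use the following theorem of Deng, Guan and Zhang \cite{DGZ} and Kim and Zhang \cite{KZ}: the squeezing function of $\Omega$ tends to $1$ at such a point. In particular, for every $\rho<1$ there is an injective holomorphic map $g:\Omega\to\B_d$ whose range contains $\rho\B_d$. Let $\alpha$ consist of the first two coordinates of $g$, and let $\beta(w)=g^{-1}(w,0)$. This shows that $\Omega$ almost retracts onto $\B_2$.

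The first assertion of the theorem now follows from Proposition \ref{sum}.

For the second, we may assume that $\Omega$ is bounded, convex and contains $0$. For $\rho<1$, the map $F\mapsto F(\rho\,\cdot)$ from the Bergman space of $\Omega$ to $H^\infty(\Omega)$ is compact, by Montel's theorem. Its domain is a Hilbert space, so it is a norm limit of finite rank operators. Hence there are uniformly bounded finite rank operators $T_n$ on $H^\infty(\Omega)$ with $T_nF\to F$ pointwise.

The map $F\mapsto(T_nF)$ takes $H^\infty(\Omega)$ into $(\sum\operatorname{ran}T_n)_{\ell_\infty}$. The pointwise limit along a free ultrafilter is a bounded left inverse for it. Every $\ell_\infty$-sum of finite-dimensional spaces is isomorphic to a complemented subspace of $C_\infty$. So each of $H^\infty(\Omega)$ and $C_\infty$ is isomorphic to a complemented subspace of the other. Since $C_\infty\cong\ell_\infty(C_\infty)$, Pe\l czy\'nski's decomposition method gives $H^\infty(\Omega)\cong C_\infty$.
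\end{proof}

\begin{proof}[Proof of Corollary \ref{ap}]
We recall Johnson's argument \cite{Jo}. Let $X$ be separable, and let $(X_n)$ be an increasing sequence of finite-dimensional subspaces with dense union. Restriction embeds $X^*$ in $(\sum X_n^*)_{\ell_\infty}$, and the pointwise limit along a free ultrafilter is a contractive left inverse. By Theorem \ref{iso}, $X^*$ is isomorphic to a complemented subspace of $H^\infty(\Omega)$.

The three properties in the statement pass to complemented subspaces. The space $\ell_1=c_0^*$ is not a Grothendieck space, and $\ell_2$ fails the Dunford--Pettis property. Finally, there are separable reflexive spaces without the approximation property \cite{En,Da}.
\end{proof}

\begin{remark}
The polynomial spaces $\mathcal P_N(\Omega)$ have uniformly bounded constants $K_G(\cdot,\ell_2)$ when $\Omega=\D$, and Corollary \ref{gt} shows that this fails for balls and polydiscs in every higher dimension. Our construction chooses many scales one after another, and we have not estimated the degree $N$ needed to factor a given space through $\mathcal P_N(\Omega)$.
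\end{remark}

\end{document}
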